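# Delocalized eta invariants of positive scalar curvature metrics are always algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xie and Yu proved that Lott's delocalized eta invariant of a positive scalar curvature metric is algebraic if the conjugacy class has polynomial growth and the group satisfies the rational Baum–Connes conjecture. We remove both hypotheses. We also show that the higher rho invariant always vanishes over the classifying space for proper actions. The main tool is an equivariant deformation of the metric that keeps Perelman's eigenvalue positive.

## 1. Introduction

Let $(M,g)$ be a closed connected spin manifold of odd dimension with positive scalar curvature. Let $\widetilde M\to M$ be a connected regular cover, for example the universal cover, with deck group $\Gamma$, fundamental domain $\mathcal F$ and Dirac operator $D$. For $h\neq1$ in $\Gamma$, Lott's invariant [Lo] is

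$$\eta_{\langle h\rangle}=\frac2{\sqrt\pi}\int_0^\infty\sum_{\gamma\in\langle h\rangle}\int_{\mathcal F}\operatorname{tr}\big(De^{-t^2D^2}\big)(x,\gamma x)\,dx\,dt. \tag{1.1}$$

### Previous results

When $\langle h\rangle$ has polynomial growth, Xie and Yu [XY] constructed a determinant map $\tau_h$ with $\tau_h(\rho)=-\frac12\eta_{\langle h\rangle}$, where $\rho\in K_1(C^*_{L,0}(\widetilde M)^\Gamma)$ is the Higson–Roe higher rho invariant. Assuming the rational Baum–Connes conjecture, they deduced that $\eta_{\langle h\rangle}$ is algebraic, and zero if $h$ has infinite order. The torsion-free case is due to Piazza and Schick [PS1]. Xie and Yu asked whether algebraicity always holds.

Chen, Wang, Xie and Yu [CWXY] extended the determinant formula to hyperbolic groups. They also proved convergence for classes of subexponential growth and for sufficiently large spectral gaps. Wang, Xie and Yu [WXY] constructed an $\ell^1$ rho invariant when the scalar curvature is large compared with the growth of $\Gamma$. In that range they could use the Bost conjecture in place of Baum–Connes.

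Several preprints of 2026 bear on the problem.

- The reduced Baum–Connes conjecture is false, and $C_r^*\Gamma$ can contain projections of any prescribed trace in $(0,1)$ [O1, Y2].
- Building on [O2], Ma, Wang, Xie, Yu and Zhu [M2] proved for all groups that the *primary* class $[D]$ vanishes in the equivariant $KO$-homology of $\underline E\Gamma$.
- The $\ell^1$-Bass conjecture is proved in [O3]. Combined with [M2] and Sections 4.1 and 5 below, it would give another route to our vanishing statements for $\eta_{\langle h\rangle}$. Its statement does not address algebraicity at torsion elements.

Our proofs do not depend on these preprints.

### New results

Section 3 defines an $\ell^1$ version $S(\,\cdot\,)$ of the group $K_1(C^*_{L,0}(\,\cdot\,)^\Gamma)$.

**Theorem A.** *The following hold for every $\Gamma$ and every $h\ne1$.*

1. *The expression (1.1) converges absolutely, even when summed over all $\gamma\neq1$.*
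2. *The class $\rho$ has a canonical lift $\rho_1\in S(\widetilde M)$, and there is a determinant map $\tau_h\colon S(\widetilde M)\to\mathbb C$ with $\tau_h(\rho_1)=-\frac12\eta_{\langle h\rangle}$.*
3. *The class $\rho_1$ maps to zero in $S(\underline E\Gamma)$. Hence $\rho$ maps to zero in $K_1(C^*_{L,0}(\underline E\Gamma)^\Gamma)$.*
4. *If $h$ has finite order $q$, then $\eta_{\langle h\rangle}\in\mathbb Q(e^{\pi i/q})$. If $h$ has infinite order, then $\eta_{\langle h\rangle}=0$. Only finitely many conjugacy classes have $\eta_{\langle h\rangle}\neq0$.*

Part 4 answers the question of Xie and Yu in their setting of positive scalar curvature. We make no claim about other invertible operators.

**Corollary B.**

1. *The Cheeger–Gromov and Atiyah–Patodi–Singer rho invariants of the Dirac operator of $(M,g)$ are algebraic. They vanish whenever $\pi_1M$ is torsion-free.*
2. *For a compact even-dimensional spin manifold with a product metric of positive scalar curvature near the boundary, the higher index lies in the image of the Baum–Connes assembly map.*

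Part 2 answers a question of [WXY] in even dimensions.

These results rest on a geometric theorem that needs no spin structure. Put $\Delta=\operatorname{tr}\nabla^2$. Let $\lambda(g,W)$ be the lowest eigenvalue of $-4\Delta+\mathrm{Sc}-W$ on $M$, and let $\lambda(g)=\lambda(g,0)$. For a function or tensor $\omega$ on $\widetilde M$, regard $\Sigma\omega=\sum_\gamma\gamma^*\omega$ as living on $M$.

**Theorem C.** *Let $(M,g_0)$ be closed and connected with $\lambda(g_0)=\kappa>0$. There exist a compact set $K\subset\widetilde M$, a continuous path of smooth metrics $(g_s)_{s\ge0}$ on $M$, a positive continuous function $\varepsilon_s\to0$, and Lipschitz functions $\psi_s,\psi^0_s\ge0$ supported in $K$ and continuous in $s$ in the supremum norm, such that $\Sigma\psi_s=\Sigma\psi_s^0=1$ and*

$$\lambda(g_s)\ge\kappa/2,\qquad |d\psi^0_s|_{g_s}\le C,\qquad \operatorname{dist}_{g_s}\ge\tfrac12\operatorname{dist}_{g_0}-C\ \text{ on }\widetilde M,$$

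$$\Sigma|d\psi_s|_{g_s}\le\varepsilon_s\,(-4\Delta_{g_s}+\mathrm{Sc}_{g_s})\quad\text{as quadratic forms.}$$

The idea of enlarging a metric along solutions of an equation of mean curvature type goes back to Schoen and Yau and is central to [O2, M2]. There one coordinate function is treated at a time, which gives families of metrics on $\widetilde M$ that need not be $\Gamma$-invariant. For $\eta_{\langle h\rangle}$ we need invariant metrics. We therefore stretch along all translates at once, infinitesimally, and keep the process smooth by adding a small multiple of the Ricci flow.

## 2. Proof of Theorem C

Notation in this section is local to it, and $n=\dim M$.

### 2.1 A functional

Fix $o\in\widetilde M$ and put $r_*=\frac12\operatorname{dist}_{g_0}(o,\cdot)$. Since $\Gamma$ grows at most exponentially, we can fix $k_0\ge1$ with $\Sigma e^{-k_0r_*/2}$ bounded. Set

$$a_\infty=\operatorname{diam}(M,g_0)+3,\qquad A=\max\{512k_0^2+30,\ 2^{14}nk_0^2/\kappa\}.$$

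We will choose an even integer $p\geq 2$ and a number $b_\infty\ge a_\infty+A+111$. For $t\ge0$ put

$$L=e^{4t},\qquad k=k_0e^t,\qquad a=a_\infty+A/k,\qquad b=b_\infty-108/k .$$

Thus $b-a\ge3$. Let

$$F(\xi)=(1+|\xi|^p)^{1/p}-1,\qquad \ell(y)=\log(1+e^y),\qquad \sigma=\ell'.$$

The function $F$ is smooth, convex and 1-Lipschitz.

A *state* $(g,r,u,t)$ consists of:

- a smooth metric $g$ on $M$ and a number $t\ge0$;
- a smooth function $r$ on $\widetilde M$ with $\sup|r-r_*|<1$, $|dr|_g\le1$, and bounded derivatives of each positive order;
- a smooth function $u\ge0$ on $\widetilde M$ which, with all its derivatives, is $O(e^{-jr_*})$ for every $j$.

Write $y=k(a-r-u)$, $z=k(r-b)$ and $V=V(r)=8Lk\,\sigma(z)$. Define

$$\mathcal E(u)=F(L\,du)+16L\,\ell(y)+Vu,\qquad W=\Sigma\mathcal E(u),\qquad J=\lambda(g,W)+\tfrac\kappa4(1-e^{-t}).$$

The three terms of $\mathcal E$ penalize the gradient of $u$, small values of $u$ near $o$, and large values of $u$ far from $o$. As $t\to\infty$ the penalties grow, while the radii $a$ and $b$ converge.

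There is an initial state $(g_0,r,u,0)$ with $J>3\kappa/4$. Let $r$ be a smoothing of $r_*$. Take a compactly supported $u$ with $|du|\le\frac12$ and $u=R_0+1$ on $\{r\le R_0\}$. Then $r+u\ge(R_0+r)/2$, so $\Sigma\ell(y)$ is uniformly small for large $R_0$. With $u$ fixed, a large $p$ makes $\Sigma F(du)$ small, and a large $b_\infty$ makes $\Sigma(Vu)$ small. This fixes all constants.

Put

$$w=1+F(L\,du),\qquad Y=L\nabla u/w,\qquad Q(Y)=|Y|^{p-2}Y\otimes Y,\qquad T=\tfrac12\Sigma\big(wQ(Y)\big).$$

Then $|Y|^p=1-w^{-p}$ and $w|Y|^p\le pF(L\,du)$. Under a variation $v$ of the metric, $W$ varies by $-\langle v,T\rangle$.

For a probability measure $m=e^{-f}d\mathrm{vol}_g$ on $M$, lifted to $\widetilde M$, put

$$\mathrm{Ric}_m=\mathrm{Ric}+\nabla^2f,\qquad E(u)=\int_{\widetilde M}\mathcal E(u)\,dm.$$

Integrals in this section are taken with respect to $m$.

### 2.2 Almost critical states

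The next proposition says that if neither $g$ nor $u$ can be improved, then increasing $t$ costs little.

**Proposition 2.1.** *For each $t_1$ there is $\epsilon>0$ with the following property. Suppose a state with $t\le t_1$ and a probability measure $m$ as above satisfy:*

- **(H1)** *$\int_M\langle v,T-\mathrm{Ric}_m\rangle\le\epsilon$ for all smooth symmetric tensors $0\le v\le g$;*
- **(H2)** *$E(u)\le E(u')+\epsilon$ for all smooth $u'$ with $0\le u'\le1/\epsilon$ and support in $\{r_*\le1/\epsilon\}$.*

*Then $\int\partial_t\mathcal E\le\frac\kappa5e^{-t}$, where the derivative is taken with $g,r,u$ fixed.*

*The same holds if $g,f,r,u$ are only $C^1$, with $|r-r_*|\le1$, $|dr|\le 1$, and $u,du$ decaying as above. In that case $\mathrm{Ric}_m$ is a distribution.*

**Proof.** Until Step 6, assume that $g,f$ are smooth and $r,u$ are $C^1$. Let $R$ be large. We write $o(1)$ for a quantity that tends to zero when first $\epsilon\to0$ and then $R\to\infty$, uniformly in the state and in $m$. Constants $C$ are uniform in the same sense.

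**Step 0: cutting off.** The choice of $k_0$ gives $\int e^{-k_0r/2}\le C$. Hence $E(0)\le C$, and so $E(u)\le C$.

Let $\zeta_R$ be a cutoff function of $r$, equal to $1$ for $r\le R/2$ and to $0$ for $r\ge R$, with $|d\zeta_R|\le 4/R$. Since $V\ge4$ on $\{r\ge R/2\}$, every $u'\ge0$ with bounded energy on $\{r<R\}$ satisfies

$$E(\zeta_Ru')\le\int_{r<R}\mathcal E(u')+C/R. \tag{2.1}$$

Truncating $u'$ at height $R$ also costs at most $C/R$. So (H2) gives $E(u)\le\inf E+o(1)$, where the infimum is over all nonnegative locally Lipschitz functions. Applying (2.1) with $R/2$ gives

$$\int_{r\ge R/2}\mathcal E(u)=o(1). \tag{2.2}$$

**Step 1: two comparison functions.** Put $I=16L\int\sigma(y)$. We claim that

$$16L\int\ell(y)\le3I+o(1),\qquad \int Vu\le18\int(1-\sigma(z))Vu+o(1). \tag{2.3}$$

For the first inequality use $u'=u+\ell(y)/k$. Then $du'=(1-\sigma(y))du-\sigma(y)dr$, so $F(L\,du')\le F(L\,du)+L\sigma(y)$. The new value of $\ell$ is $\log(1+\sigma(y))\le\sigma(y)$, and $V(u'-u)\le8L\ell(y)$. Almost minimality gives $8L\int\ell(y)\le17L\int\sigma(y)+o(1)$, which suffices.

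For the second use $u'=(1-\zeta(z))u$, where $\zeta=0$ on $z\le0$, $\zeta=1$ on $z\ge2$, and $0\le\zeta'\le1$. Each of the first two terms of $\mathcal E$ increases by at most $Lku\,1_{z\ge0}\le Vu/4$. For the second term this uses $16e^{k(a-b)}\le1$. Hence $\int_{z\ge2}Vu\le\frac12\int Vu+o(1)$. Since $1-\sigma\ge1/9$ on $z\le2$, the claim follows.

**Step 2: an auxiliary problem.** Embed $\Omega=\{r<R+3\}$ in a closed manifold $\widehat M$ by doubling a larger domain. Extend $g,m,r$ so that $|dr|\le1$, $r\ge R+3$ off $\Omega$, and $\int_{\widehat M\setminus\Omega}e^{-k_0r}=o(1)$. The last condition is arranged by making the density small on the added part.

Given $j$, choose a smooth function $\hat V(r)\ge V(r)$ with $\hat V=V$ for $r\le R$, with $\hat V\ge j$ for $r\ge R+3$, and with

$$0\le\hat V'\le k\hat V+\hat V^2/(8L). \tag{2.4}$$

This is possible because $V'\le kV$, and a solution of $\hat V'=\hat V^2/(8L)$ that starts above $4L$ blows up within distance $2$.

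For $\mu>0$ let $\hat u$ minimize

$$\hat E(\hat u)=\int_{\widehat M}F(L\,d\hat u)+\tfrac\mu2|d\hat u|^2+16L\,\ell(\hat y)+\hat V\sqrt{\hat u^2+\mu^2}.$$

The symbols $\hat y,\hat w,\hat Y,\hat I$ denote the corresponding quantities formed from $\hat u$. The functional is convex and coercive. Its Euler–Lagrange equation is uniformly elliptic, so $\hat u\in C^{2,\alpha}$. The equation reads

$$\operatorname{div}_mX=H:=\hat V\theta-\Pi,$$

where

$$X=L|\hat Y|^{p-2}\hat Y+\mu\nabla\hat u,\qquad \theta=\frac{\hat u}{\sqrt{\hat u^2+\mu^2}},\qquad \Pi=16Lk\,\sigma(\hat y).$$

The maximum principle gives $\hat u>0$. As a function of $(r,\hat u)$, the right side satisfies $H_{\hat u}\ge0$ and $0\le H_r\le\hat V'\theta+k\Pi$. Integrating the equation gives $\int\hat V\theta=\int\Pi=k\hat I$.

With the state fixed, we will let $\mu\to0$ and then $j\to\infty$. Errors that vanish in this limit are absorbed into $o(1)$. For small $\mu$ we have $\hat I\le\hat E(\hat u)\le C$. In particular $\mu\nabla\hat u\to0$ in $L^2$.

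We have $\hat E(\zeta_Ru)\le\inf E+o(1)$, and (2.1) gives $\hat E(\hat u)\ge\inf E-o(1)$. By the Euler–Lagrange equation, $\hat E(\zeta_Ru)-\hat E(\hat u)$ is the sum of the integrated first-order Taylor remainders of the four convex terms. So each of these integrals is $o(1)$.

On $\Omega_0=\{r<R/2\}$, the remainder of $F$ is

$$w\big(1-\hat w^{1-p}w^{-1}-|\hat Y|^{p-2}\langle\hat Y,Y\rangle\big)\ge c_p\,w|Y-\hat Y|^p.$$

Indeed, $p$ times the bracket is the Taylor remainder of $(x,Y)\mapsto x^p+|Y|^p$ between $(\hat w^{-1},\hat Y)$ and $(w^{-1},Y)$, and this function equals $1$ at both points.

The remainder of $\ell$ between $\hat y$ and a value $y$ is the relative entropy of two Bernoulli laws. It is therefore at least $(\sqrt{\sigma(\hat y)}-\sqrt{\sigma(y)})^2\geq\frac12\sigma(\hat y)-\sigma(y)$.

Now $|Q(Y)-Q(\hat Y)|\le C(|Y|^{p-1}|Y-\hat Y|+|Y-\hat Y|^p)$ and $\int w|Y|^p\le C$. Using Hölder's inequality, we obtain

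$$\int_{\Omega_0}w\,|Q(Y)-Q(\hat Y)|=o(1),\qquad \hat I\le2I+o(1). \tag{2.5}$$

**Step 3: Bochner's formula.** Both $\nabla X$ and $\nabla\hat Y$ are a positive semidefinite symmetric matrix times $\nabla^2\hat u$. Hence $\operatorname{tr}(\nabla X\circ\nabla\hat Y)\ge0$. The integrated Bochner identity gives

$$\int\mathrm{Ric}_m(X,\hat Y)=\int\Big(H\operatorname{div}_m\hat Y-\operatorname{tr}(\nabla X\circ\nabla\hat Y)\Big)\le-\int\hat Y(H)\le\mathcal K:=\int H_r|\hat Y|.$$

Write $o_\mu(1)$ for terms that vanish as $\mu\to0$ with everything else fixed. Then

$$\int H^2=-\int X(H)\le L\mathcal K+o_\mu(1).$$

Since $\Pi\le16Lk$, it follows that

$$\int(\hat V\theta)^2\le2L\mathcal K+32Lk^2\hat I+o_\mu(1). \tag{2.6}$$

Testing the equation with $\min(\hat u,\sqrt\mu)$ shows that $\int_{\hat u<\sqrt\mu}|\hat Y|^p=o_\mu(1)$. Elsewhere $\theta\ge(1+\mu)^{-1/2}$. So $\int(1-\theta)|\hat Y|=o_\mu(1)$. By (2.4) and (2.6),

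$$\mathcal K\le2k^2\hat I+\frac1{8L}\int(\hat V\theta)^2+o_\mu(1)\le6k^2\hat I+\frac{\mathcal K}4+o_\mu(1).$$

Thus $\mathcal K\le8k^2\hat I+o_\mu(1)$.

Now (2.6) gives $\int_{\widehat M\setminus\Omega}\theta^2\le C/j^2+o_\mu(1)$. So $\hat Y\to0$ in $L^1(\widehat M\setminus\Omega)$ in our iterated limit. The tensor $\mathrm{Ric}_m$ does not depend on $\mu$ or $j$. We conclude that

$$\int_\Omega\langle\mathrm{Ric}_m,Q(\hat Y)\rangle\le16k^2I/L+o(1). \tag{2.7}$$

**Step 4: using (H1).** The tensor $v=\Sigma(1_\Omega Q(\hat Y))$ satisfies $0\le v\le N_R\,g$. Here $N_R$ is the multiplicity of the translates of $\{r_*<R+4\}$, which does not depend on the state. By approximation, (H1) applies to $v/N_R$. Put

$$v_1=\Sigma(1_{\Omega_0}Q(\hat Y)),\qquad v_2=\Sigma(1_{\Omega_0}Q(Y)),\qquad v_3=\Sigma(1_{\Omega_0}wQ(Y)).$$

Then $v_1\le v$ and $v_2\le v_3\le2T$. So (2.7) gives

$$\mathcal G:=\int_M\langle v_1,v_3\rangle\le32k^2I/L+o(1).$$

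Pointwise,

$$\operatorname{tr}v_2\le\sqrt n\,|v_2|\le\sqrt{2n\langle v_1,v_2\rangle}+\sqrt n\,|v_1-v_2|.$$

Since $m(M)=1$, this and (2.5) yield $\int_{\Omega_0}|Y|^p\le\sqrt{2n\mathcal G}+o(1)$. Keeping only the diagonal terms of the double sum $\langle v_1,v_3\rangle$ yields $\int_{\Omega_0}w|Y|^{2p}\le\mathcal G+o(1)$.

If $|Y|^p\le\frac12$ then $w\le2$. Hence $w|Y|^p\le2|Y|^p+2w|Y|^{2p}$ everywhere. Together with (2.2), this gives

$$\int w|Y|^p\le16k_0e^{-t}\sqrt{nI}+64k_0^2I+o(1). \tag{2.8}$$

**Step 5: the derivative in $t$.** We have $\partial_ty=y-A$ and $\partial_tz=z-108$. Also $y\sigma(y)\le\ell(y)$ and $z(1-\sigma(z))\le1$. Therefore

$$\partial_t\mathcal E\le4w|Y|^p+16L\big(5\ell(y)-A\sigma(y)\big)+\big(6-108(1-\sigma(z))\big)Vu .$$

By (2.3), (2.8) and the choice of $A$,

$$\int\partial_t\mathcal E\le64k_0e^{-t}\sqrt{nI}-\frac A2I+o(1)\le\frac{2^{11}nk_0^2}Ae^{-2t}+o(1)\le\frac\kappa8e^{-t}+o(1).$$

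Choosing $R$ large and then $\epsilon$ small proves the proposition for smooth $g,f$.

**Step 6: $C^1$ data.** Let $S_\nu$ be mollification in charts, glued by a partition of unity. The tensor $\mathrm{Ric}_m$ is linear in the second derivatives of $(g,f)$, with coefficients depending smoothly on $g$, up to continuous terms. Friedrichs' commutator lemma therefore shows that the weighted Ricci tensor of $(S_\nu g,S_\nu f)$ differs from $S_\nu\mathrm{Ric}_m$ by a term tending uniformly to zero.

The adjoint of $S_\nu$ preserves nonnegativity of tensors. It preserves the bound $v\le g$ up to a factor tending to $1$. Rescale $S_\nu g$ by a factor tending to $1$ so that $|dr|\le1$, and renormalize the measure. For small $\nu$ the smoothed data satisfy (H1) and (H2) with $2\epsilon$. Halve $\epsilon$ and pass to the limit. ∎

### 2.3 The deformation

**Proposition 2.2.** *For each $t_1$ there is $\vartheta>0$ with the following property. From every state with $t\le t_1$ there is a path of states along which $t$ and $J$ are nondecreasing and $J$ increases by at least $\vartheta$.*

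**Proof.** Take $\epsilon<\frac\kappa{20}e^{-t_1-1}$ as in Proposition 2.1 for $t_1+1$. Let $\bar g$ be the metric of the given state, and let $Z$ be the DeTurck field of $g$ relative to $\bar g$. For small $\delta>0$ consider

$$\begin{aligned}
\partial_sg&=\delta(-2\mathrm{Ric}+\mathcal L_Zg)+v, &\qquad \partial_sr&=\delta g^{ij}\bar\nabla_i\bar\nabla_jr,\\
\partial_su&=\delta g^{ij}\bar\nabla_i\bar\nabla_ju+\beta(u'-u), & \partial_st&=\alpha .
\end{aligned} \tag{2.9}$$

The *control* $(v,\beta,u',\alpha)$ is piecewise constant in $s$. At each time it is one of the following three kinds, with the other terms set to zero. In the table, $m=\varphi^2d\mathrm{vol}_g$, where $\varphi$ is the normalized positive eigenfunction for $\lambda(g,W)$.

| Control | Gain |
|---|---|
| a smooth $v$ with $0\le v\le2\bar g$ | $\int\langle v,T-\mathrm{Ric}_m\rangle$ |
| $\beta=1$ and $u'$ as in (H2) | $E(u)-E(u')$ |
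| $\alpha=1$ | $\frac\kappa4e^{-t}-\int\partial_t\mathcal E$ |

**A uniform existence time.** We use the standard small-data theory of the Ricci–DeTurck flow (compare [KL]). For small $\delta$, the metric $\bar g/\delta$ has geometry bounded by dimensional constants. With respect to this metric, $\mathsf h=(g-\bar g)/\delta$ satisfies

$$(\partial_s-\bar\Delta)\mathsf h=f_0+\operatorname{div}f_1,\qquad \mathsf h(0)=0.$$

While $|\mathsf h|\le\frac12$, we have $|f_0|\le C_n(1+|\bar\nabla\mathsf h|^2)$, and $f_1$ is of the form $\mathsf h*\bar\nabla\mathsf h$ with coefficients smooth in $\mathsf h$. The linear Schauder estimate is

$$\sup_{s\le s_0}\|\mathsf h\|_{C^{1,1/2}}\le C_n\Big(s_0^{1/4}\sup|f_0|+\sup_{s\le s_0}\|f_1\|_{C^{0,1/2}}\Big).$$

The contraction principle gives a solution with $\bar g/2\le g\le2\bar g$ on $[0,s_0]$. Here $s_0\le1$ *depends only on $n$*. The solution is smooth by parabolic regularity.

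The equations for $r$ and $u$ are then linear. Note that $g^{ij}\bar\nabla_i\bar\nabla_j=\Delta+Z$ on functions. Since $v\ge0$, we have $(\partial_s-\delta\Delta-\delta Z)|dr|^2\le0$, so the bound $|dr|\le1$ persists. The maximum principle also shows that $r$ moves by $O(\delta)$, and that $0\le u\le C_je^{-jr_*}$ for all $j$. Interior estimates at scale $\sqrt\delta$ give $|du|\le C_j\delta^{-1/2}e^{-jr_*}$. The constants $C_j$ are independent of $\delta$ and of the control. So for small $\delta$, (2.9) defines a path of states.

**The derivative of $J$.** We have $\lambda(g,W)=\min_m\int(\mathrm{Sc}+|df|^2-W)\,dm$. At the minimizer, the derivative of this expression does not depend on how $m$ is varied. Perelman's formulas [Pe, §1] therefore apply. The control contributes at least its gain to $dJ/ds$; for the second kind this uses convexity of $E$. The terms involving $Z$ contribute nothing, by diffeomorphism invariance. The remaining terms contribute

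$$\delta\int_M\big(2|\mathrm{Ric}_m|^2-\square W\big),$$

where $\square$ is the heat operator along the Ricci flow coupled with the heat flow of $r$ and $u$.

By convexity and Bochner's formula, $\square F(L\,du)\le0$ and $\square\ell(y)\le0$. Also

$$\square(Vu)=-V''|dr|^2u-2V'\langle dr,du\rangle\le C(u+|du|).$$

Hence $dJ/ds\ge\text{gain}-C\sqrt\delta$. Fix $\delta$ so small that $C\sqrt\delta\le\epsilon/4$.

**Choosing the control.** Consider all tuples $(g,r,u,t,m)$ that can be reached by any control within time $s_0$. The functions $g$, $r$, $u$ have locally uniform $C^{1,1/2}$ bounds, and $u,du$ decay uniformly.

Scalar curvature is a divergence of first-order terms plus first-order terms. So $\varphi$ solves a divergence-form equation with uniformly Hölder coefficients. It is bounded in $C^{1,1/2}$ and bounded away from zero [GT, Chapter 8]. The set of tuples therefore has compact closure in the local $C^1$ topology.

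The gain of each fixed control is continuous on this closure; for the first kind, integrate by parts once. By Proposition 2.1, at each point of the closure some control has gain greater than $\epsilon$. By compactness, finitely many controls suffice.

Solutions that use only these finitely many smooth controls satisfy uniform bounds on all spatial derivatives. Along them the gains are uniformly continuous in $s$. Subdivide $[0,s_0]$ finely. At the start of each subinterval choose one of these controls with gain greater than $\epsilon$. Its gain stays above $\epsilon/2$ on that subinterval. Thus $dJ/ds\ge\epsilon/4$ throughout, and we can take $\vartheta=\epsilon s_0/4$. ∎

### 2.4 Conclusion

Starting from any state with $J>3\kappa/4$, we can reach $t>t_1$ while keeping $J>3\kappa/4$. To see this, iterate Proposition 2.2. Either $t$ exceeds $t_1$, or $J$ becomes arbitrarily large. In the second case, shrink $u$ linearly to $0$ and then increase $t$ to $t_1+1$. This lowers $J$ by at most $\sup_{t\le t_1+1}\sup\Sigma\mathcal E(0)\le C(t_1)$.

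Concatenating, we get a path of states with $t\to\infty$ and

$$-4\Delta+\mathrm{Sc}\ge\kappa/2+W.$$

The distance bound in Theorem C follows from $|dr|\le1$ and equivariance. Put $K=\{r_*\le b_\infty+2\}$ and

$$\chi=\min\{1,(a_\infty-1-r)_+\},\qquad \zeta=\min\{1,(b_\infty+1-r)_+\},\qquad \omega=\max\{\chi,\zeta u\}.$$

Then $\Sigma\omega\ge\Sigma\chi\ge1$. Where $\chi>\zeta u$ we have $y\ge0$, so $L|d\chi|\le L\le\mathcal E$. Everywhere, $L|d(\zeta u)|\le1_K+F(L\,du)+Vu$. Hence $L\,\Sigma|d\omega|\le C+W$ almost everywhere.

The functions $\psi_s=\omega/\Sigma\omega$ and $\psi_s^0=\chi/\Sigma\chi$ have the required properties, with $\varepsilon_s=C/L$. ∎

## 3. $\ell^1$ localization algebras

Our Hilbert spaces have the form $\ell^2(\Gamma)\otimes\mathcal H_0$. For a covering, $\mathcal H_0$ consists of the sections over a fundamental domain. An equivariant operator $a$ has coefficients $a_\gamma\in\mathcal B(\mathcal H_0)$. We use three algebras:

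- $\mathcal M$, where $\|a\|_1=\sum\|a_\gamma\|<\infty$;
- its ideal $\mathcal A$, where all $a_\gamma$ are compact;
- its ideal $\mathcal A^1$, where $\sum\|a_\gamma\|_{\mathrm{tr}}<\infty$.

Since $\mathcal A^1$ is a dense ideal in $\mathcal A$, the two have the same $K$-theory. The functional $\operatorname{tr}_h(a)=\sum_{\gamma\in\langle h\rangle}\operatorname{Tr}a_\gamma$ vanishes on $[\mathcal A^1,\mathcal M]$. For a piecewise $C^1$ path of invertibles in $1+\mathcal A^1$, we use the de la Harpe–Skandalis integral as in [XY]:

$$\operatorname{Det}_h(w)=\frac1{2\pi i}\int\operatorname{tr}_h(w^{-1}\dot w).$$

Call a family $a(x)$ *dominated* if $\sum_\gamma\sup_x\|a_\gamma(x)\|<\infty$. This sum is a Banach algebra norm on families.

Let $P$ be a proper cocompact $\Gamma$-complex. Choose a countable bounded set $P_0$ with $\Gamma P_0$ dense, and use the module $\ell^2(\Gamma\times P_0)\otimes\ell^2$ over $P$. Let $\mathcal A_L(P)$ consist of the dominated, uniformly continuous paths $a\colon[0,\infty)\to\mathcal A$ with $\|[a(\tau),f]\|\to0$ for all $f\in C_0(P)$. Let $\mathcal A_{L,0}(P)$ be the ideal where $a(0)=0$, and put

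$$S(P)=K_1(\mathcal A_{L,0}(P)).$$

For $E\Gamma$ and $\underline E\Gamma$, take direct limits over cocompact subcomplexes.

Operators on a module that lies over $P$ through an equivariant map $\Psi$ are transported by the usual covering isometries

$$\mathsf V\xi=\sum_{\gamma,z}\delta_{\gamma,z}\otimes(\beta_z\circ\Psi)\gamma^{-1}\xi.$$

Here $\beta_z$ is supported near $z$, the translates of the $\beta_z^2$ form a partition of unity, and the mesh tends to zero as $\tau\to\infty$. If $\Psi$ varies continuously and $\Psi(\mathcal F)$ stays bounded, these isometries form a continuous dominated family. We replace $w$ by $1+\mathsf V(w-1)\mathsf V^*$ without comment. For differentiable $\mathsf V$ this does not change $\operatorname{Det}_h$, because $\mathsf V^*\dot{\mathsf V}+\dot{\mathsf V}^*\mathsf V=0$.

The inclusion $\mathcal A_L(P)\subset C_L^*(P)^\Gamma$ is an isomorphism on $K$-theory. Indeed, in both algebras the paths tending to zero form a contractible ideal. Modulo this ideal only a fixed finite set of coefficients survives, so the two quotients coincide. The localization algebra computes equivariant $K$-homology [Y1; WY, Chapter 6]. We get a natural exact sequence

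$$K_0^\Gamma(P)\xrightarrow{\ \mu\ }K_0(\mathcal A)\xrightarrow{\ \partial\ }S(P)\longrightarrow K_1^\Gamma(P). \tag{3.1}$$

By Bott periodicity, the classes $\partial x$ are those represented by loops. With the sign convention of [XY], the loop corresponding to $x$ has $\operatorname{Det}_h=-\operatorname{tr}_h(x)$.

We quote two facts, both also used in [XY].

- **(F1)** The map $K_*^\Gamma(E\Gamma)\to K_*^\Gamma(\underline E\Gamma)$ is rationally injective [BCH, §7].
- **(F2)** Let $x\in K_0^\Gamma(P)$. Then $\operatorname{tr}_h\mu(x)=0$ if $h$ has no fixed point in $P$, and $\operatorname{tr}_h\mu(x)\in\mathbb Q(e^{\pi i/q})$ if $h$ has order $q$.

For (F2), one represents $x$ by a twisted Dirac operator on a proper cocompact spin$^c$ manifold [BHS] and applies the fixed point formula of [WW]. The result is a combination of rational orbifold characteristic numbers with coefficients in $\mathbb Q(e^{\pi i/q})$. As observed in [XY, Appendix A], no growth condition is needed.

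We also need homotopy invariance without uniform continuity. The proof is the usual stacking argument for localization algebras.

**Lemma 3.1.** *Let $w(\theta,\tau)$, for $(\theta,\tau)\in[0,1]\times[0,\infty)$, be a continuous family of invertibles in $1+\mathcal A$. Suppose that $w^{\pm1}$ are dominated, $w(\theta,0)=1$, and $\sup_\theta\|[w(\theta,\tau),f]\|\to0$ for all $f\in C_0(P)$. Then $w(0,\cdot)$ and $w(1,\cdot)$, slowed down if necessary to be uniformly continuous, define the same class in $S(P)$.*

**Proof.** Suppose that paths $w_0,w_1,\dots$ satisfy these conditions uniformly and are uniformly equicontinuous. Suppose also that only finitely many differ from $1$ on each bounded interval. Then $\bigoplus w_j$ is an invertible in $1+\mathcal A_{L,0}$. If $\sup_{j,\tau}\|w_j-w_{j+1}\|$ is small enough, domination makes $\bigoplus w_j$ and $\bigoplus w_{j+1}$ close in that algebra. They are then homotopic, so $[w_0]=0$.

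Apply this first to

$$w_j(\tau)=w\big(\max\{\varsigma(\tau),\tau-j\epsilon\}\big)\,w(\varsigma(\tau))^{-1},$$

where $w$ is a single uniformly continuous path and $\varsigma$ is a 1-Lipschitz homeomorphism of $[0,\infty)$. It shows that slowing down does not change the class.

For the lemma we may assume $w(1,\cdot)=1$. Take $w_j(\tau)=w(\min\{1,j\epsilon(\tau)\},\tau)$ with $\epsilon(\tau)>0$ continuous and small enough, and slow all these paths down simultaneously. ∎

## 4. Convergence, and vanishing of the rho class

### 4.1 Convergence

We use Kato's inequality for the heat kernel, as in [M1]. By the Lichnerowicz formula and semigroup domination [HSU], $|e^{-tD^2}(x,x')|$ is bounded by the kernel of $e^{-t(-\Delta+\mathrm{Sc}/4)}$. Summing the latter over $\Gamma$ gives the corresponding kernel on $M$. Hence

$$\int_{\mathcal F\times\widetilde M}|e^{-tD^2}(x,x')|\le Ce^{-t\lambda(g)/4}.$$

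The kernel of $e^{-D^2}$ and its derivatives have Gaussian decay. Composing with this kernel on both sides gives

$$\|e^{-tD^2}\|_{\mathcal A^1}+\|De^{-tD^2}\|_{\mathcal A^1}\le Ce^{-t\lambda(g)/4}\qquad(t\ge1). \tag{4.1}$$

This holds for any metric, with $C$ depending on the metric. For $t\le1$, the standard off-diagonal estimates give

$$\sum_{\gamma\ne1}\sup_{x\in\mathcal F}|De^{-tD^2}(x,\gamma x)|\le Ce^{-1/(Ct)}.$$

This proves Theorem A(1).

### 4.2 The rho class

Put $U(x)=\exp(\pi i(\operatorname{erf}x+1))$. The class $\rho$ is represented by $\tau\mapsto U(D/\tau)$, with value $1$ at $\tau=0$ [XY, §4].

Apply Theorem C with $g_0=g$. Let $D_s$ be the Dirac operator of $g_s$, and identify the spinor spaces in the standard pointwise way.

For a spinor $\xi$ on $\widetilde M$, the function $\varphi=(\Sigma|\xi|^2)^{1/2}$ satisfies $|d\varphi|^2\le\Sigma|\nabla\xi|^2$. The Lichnerowicz formula and Theorem C therefore give

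$$D_s^2\ge\kappa/8,\qquad \int|d\psi_s|\,|\xi|^2\le4\varepsilon_s\|D_s\xi\|^2 .$$

In particular $\big\||d\psi_s|^{1/2}(D_s\pm i\tau)^{-1}\big\|^2\le4\varepsilon_s$. The resolvent identity yields

$$\|[(D_s/\tau\pm i)^{-1},\psi_s]\|\le4\varepsilon_s\tau,\qquad \|[(D_s/\tau\pm i)^{-1},\psi_s^0]\|\le C/\tau. \tag{4.2}$$

**Lemma 4.1.** *The family $U(D_s/\tau)$, for $(s,\tau)\in[0,\infty)^2$, is continuous and dominated.*

**Proof.** Norm continuity follows from continuity of the resolvents and the uniform spectral gap.

By finite propagation speed and the distance bound in Theorem C, the coefficients of $\operatorname{erf}(D_s/\tau)$ have Gaussian decay in $\gamma$, uniformly for $s\geq 0$ and $\tau\ge1$. The same holds for $e^{-tD_s^2}$ and $D_se^{-tD_s^2}$ when $t$ lies in a compact subset of $(0,\infty)$. So these families are dominated.

For an interval $\mathcal I$ put $\|a\|_{\mathcal I}=\sum_\gamma\sup_{s\in\mathcal I}\|a_\gamma(s)\|$. We claim that $[0,\infty)$ is covered by finitely many intervals on each of which $\|e^{-t_0D_s^2}\|_{\mathcal I}<1$ for some $t_0$.

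A fixed finite sum of translates of $\psi_s$ equals $1$ on $\mathcal F$. It vanishes on $\gamma\mathcal F$ for $\gamma$ outside a finite set $\Gamma_0$ that is independent of $s$. By (4.2), for any fixed $t_0$, the coefficients of $e^{-t_0D_s^2}$ outside $\Gamma_0$ tend to zero as $s\to\infty$. Choose $t_0$ with $|\Gamma_0|e^{-t_0\kappa/8}<1$. Dominated convergence gives the claim on some interval $[s_1,\infty)$.

Near each point of $[0,s_1]$ the claim follows from (4.1) and dominated convergence. Compactness completes the proof of the claim.

By submultiplicativity, $\|D_se^{-t^2D_s^2}\|_{[0,\infty)}\le Ce^{-t^2/C}$ for $t\ge1$. Hence the family

$$\operatorname{erf}(D_s/\tau)=\operatorname{erf}(D_s)+\frac2{\sqrt\pi}\int_1^{1/\tau}D_se^{-t^2D_s^2}\,dt\qquad(\tau\le1)$$

is dominated. So is its exponential. ∎

Thus $\rho_1=[U(D/\tau)]\in S(\widetilde M)$ is defined, and it lifts $\rho$.

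**Proof of Theorem A(3).** Let $P$ be the nerve of the cover $\{\gamma K\}$. It is a proper cocompact $\Gamma$-complex. Put

$$\psi_{s,\tau}=(1-c)\psi_s+c\,\psi^0_s,\qquad c=\min\{1,\varepsilon_s\tau^2\}.$$

The translates of $\psi_{s,\tau}$ are the barycentric coordinates of an equivariant map $\Psi_{s,\tau}\colon\widetilde M\to P$. By (4.2),

$$\|[(D_s/\tau\pm i)^{-1},\psi_{s,\tau}]\|\le C\min\{\sqrt{\varepsilon_s},\,1/\tau\}.$$

By the Stone–Weierstrass theorem, $\|[U(D_s/\tau),f\circ\Psi_{s,\tau}]\|\to0$ as $s+\tau\to\infty$, for every $f\in C_0(P)$.

Apply Lemma 3.1 to the rays $\tau\mapsto(\theta\tau,(1-\theta)\tau)$ in the quadrant. The ray $\theta=0$ gives the image of $\rho_1$ in $S(P)$. The ray $\theta=1$ gives the constant path $1$. So $\rho_1$ vanishes in $S(P)$, and hence in $S(\underline E\Gamma)$. ∎

## 5. The determinant map

Let $Z$ be a *free* cocompact $\Gamma$-complex. A *cycle* is a closed Riemannian spin manifold $N$, with components of odd dimensions, together with a Lipschitz map to $Z/\Gamma$. We allow $N$ to be empty. Let $D_N$ be the Dirac operator on the induced $\Gamma$-cover.

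A *geometric path* is a piecewise $C^1$ path of invertibles in $1+\mathcal A^1$ that starts at $1$ and equals $U(D_N/\tau)$ for large $\tau$, for some cycle $N$. The integral $\operatorname{Det}_h$ of such a path converges by the small-time estimate in §4.1.

**Lemma 5.1.** *Suppose $[D_N]=0$ in $K_1(Z/\Gamma)$. After replacing $N$ by a positive multiple, there is a continuous dominated family of unitaries $w(\theta,\tau)$, for $\theta\in[0,1]$ and $\tau\ge1$, such that:*

- *$w(0,\tau)=U(D_N/\tau)$ and $w(1,\tau)=1$;*
- *the family asymptotically commutes with $C_0(Z)$, uniformly in $\theta$;*
- *$\operatorname{Det}_hw(\cdot,\tau)\to0$ as $\tau\to\infty$.*

**Proof.** Call an equivariant self-adjoint operator $B$ over $Z$ *tame* if $e^{i\xi B}$ has propagation at most $C|\xi|$, and $\operatorname{tr}_1e^{-tB^2}\le Ct^{-\nu}$ for $t\le1$. Here $\operatorname{tr}_1$ is the von Neumann trace.

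Call $B$ *negligible* if it is tame and there is an equivariant self-adjoint involution $\iota$, commuting with $C_0(Z)$, such that $(B+c\iota)^2\ge B^2+c^2$ for all $c\ge0$. We first find a unitary equivalence over $Z$

$$D_N\oplus B'\cong B''+\Xi, \tag{5.1}$$

with $B',B''$ negligible and $\Xi$ bounded and commuting with $C_0(Z)$.

Choose closed spin manifolds $N_i\to Z/\Gamma$ whose fundamental classes form a basis of odd rational homology. Their classes form a basis of $K_1(Z/\Gamma)\otimes\mathbb Q$. They also form a basis of odd rational spin bordism over $\Omega_*^{\mathrm{spin}}\otimes\mathbb Q$. After taking a multiple of $N$, we can therefore write

$$N':=N\sqcup\bigsqcup_iN_i\times X_i=\partial W$$

over $Z/\Gamma$. Here each $X_i$ is a closed spin manifold with even-dimensional components, and its total index is zero.

Since this index is zero, there is an odd involution anticommuting with $D_{X_i}$. Off the kernel, take $i\epsilon\operatorname{sgn}D_{X_i}$, where $\epsilon$ is the grading. On the kernel, take any odd self-adjoint involution. Thus $D_{N_i\times X_i}$ is negligible.

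Next we use the harmonic oscillator, as in the proof of bordism invariance in [Br]. On the cover of $N'\times\mathbb R$, let $B_{\rm cyl}$ be the Dirac operator plus $x\epsilon$. For the appropriate sign of the grading $\epsilon$, and with Pauli matrices $\sigma_j$,

$$B_{\rm cyl}=D_{N'}\otimes\sigma_3+1\otimes O,\qquad O=x\sigma_1-i\sigma_2\partial_x .$$

The kernel of $O$ is one-dimensional, and $\sigma_3=1$ on it. So $B_{\rm cyl}=D_{N'}\oplus B_1$, where $B_1$ is negligible with $\iota=i\sigma_3\operatorname{sgn}O$.

Let $W_+$ be $W$ with a cylindrical end $x\to+\infty$. Let $W_-$ be its mirror image, with end $x\to-\infty$. On their covers, let $B_+$ and $B_-$ be the Dirac operators plus $\max(x,0)\epsilon$ and $\min(x,0)\epsilon$ respectively. Both are negligible, with $\iota=\pm\epsilon$. So is the Dirac operator $B_0$ of the double of $W$, with $\iota=\epsilon$.

Cutting $W_+\sqcup W_-$ along the two necks and regluing gives the cylinder and the double. Rotate the two copies of the neck into each other through an angle that goes from $0$ to $\pi/2$ along the neck. This identifies $B_{\rm cyl}\oplus B_0$ with $B_+\oplus B_-$ plus a bounded bundle endomorphism. All maps to $Z/\Gamma$ are taken constant in $x$, so the identification commutes with $C_0(Z)$. This proves (5.1).

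Now apply $B\mapsto U(B/\tau)$ to the following three paths in turn:

$$D_N\oplus(B'+c\iota')\ \ (c\colon\infty\to0),\qquad B''+c\,\Xi\ \ (c\colon1\to0),\qquad B''+c\iota''\ \ (c\colon0\to\infty).$$

All these operators have a common propagation speed, by Trotter's formula. This gives domination and uniform asymptotic commutation. The spectral gap gives continuity at $c=\infty$.

It remains to estimate the determinant. Let $B_c$ be the varying summand. The min–max principle gives $\operatorname{tr}_1e^{-tB_c^2}\le Ct^{-\nu}e^{-tc^2}$ for $t\le1$.

Partition $Z$ into translates of finitely many small Borel sets $E_i$. Consider a block of $e^{-tB_c^2/4}$ between two pieces at distance $d$. Its operator norm is at most $Ce^{-d^2/(Ct)}$, and its Hilbert–Schmidt norm is controlled by the trace bound. Interpolate to the Schatten 4-norm and multiply four factors. This shows that $e^{-tB_c^2}\in\mathcal A^1$. Because the action is free and the $E_i$ are small, it also gives

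$$\sum_i\sum_{\gamma\ne1}\|1_{E_i}e^{-tB_c^2}1_{\gamma E_i}\|_{\mathrm{tr}}\le Ce^{-(1/t+tc^2)/C}. \tag{5.2}$$

The function $(U(x)-1)e^{x^2/2}$ is entire and rapidly decreasing on horizontal strips. Its Fourier transform therefore decays faster than any exponential. So $U(B_c/\tau)-1$ is an element of $\mathcal M$ times a heat operator, and by Duhamel's formula it is $C^1$ in $\mathcal A^1$. Cyclicity of the trace gives

$$\frac1{2\pi i}\operatorname{tr}_h\big(U(B_c/\tau)^{-1}\partial_cU(B_c/\tau)\big)=\frac1{\sqrt\pi\,\tau}\operatorname{tr}_h\big(\dot B_c\,e^{-B_c^2/\tau^2}\big).$$

The operator $\dot B_c$ is bounded and commutes with $C_0(Z)$. By (5.2), the integral over $c$ is $O(e^{-\tau^2/C})$. ∎

**Proposition 5.2.** *There is a unique homomorphism $\tau_h\colon S(Z)\to\mathbb C$ that equals $\operatorname{Det}_h$ on geometric paths. It is natural in $Z$ and satisfies $\tau_h\circ\partial=-\operatorname{tr}_h$.*

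**Proof.** Geometric paths are closed under direct sums. They are closed under inverses because $U(-x)=U(x)^{-1}$.

Every class $[w]$ has a positive multiple represented by a geometric path. Indeed, cycles generate $K_1(Z/\Gamma)$ rationally. After taking a multiple and stabilizing, we can write $w=z_1w_N$. Here $w_N(\tau)=U(D_N/\tau)$ for $\tau\ge1$, and $z_\theta$ is a path of invertibles in $1+\mathcal A_L(Z)$ with $z_0=1$. Deform $w$ to $z_{(1-\tau)_+}(\tau)\,w_N(\tau)$. Then approximate it on $[0,1]$ by a piecewise linear path in $1+\mathcal A^1$.

It remains to show that a geometric path $w$ with $[w]=0$ has $\operatorname{Det}_h(w)=0$. Its cycle satisfies $[D_N]=0$, so Lemma 5.1 applies after taking a multiple. For large $\tau$, follow $w$ up to time $\tau$ and return to $1$ along the path given by that lemma. By Lemma 3.1, this loop represents $[w]=0$.

By (3.1), the corresponding class in $K_0(\mathcal A)$ lies in $\mu(K_0^\Gamma(Z))$. Since $Z$ is free, (F2) shows that the loop has determinant zero. Letting $\tau\to\infty$ gives $\operatorname{Det}_h(w)=0$.

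Naturality holds because covering isometries preserve $\operatorname{Det}_h$. The last formula holds because loops are geometric paths. ∎

## 6. End of the proofs

**Proof of Theorem A(2).** We have

$$U(D/\tau)=\exp\Big(-2\sqrt\pi\,i\int_{1/\tau}^\infty De^{-t^2D^2}\,dt\Big).$$

By (4.1), this is a geometric path. Hence

$$\tau_h(\rho_1)=-\frac1{\sqrt\pi}\int_0^\infty\operatorname{tr}_h(De^{-t^2D^2})\,dt=-\frac12\eta_{\langle h\rangle}.\qquad∎$$

**Proof of Theorem A(4).** Regard $\rho_1$ as an element of $S(E\Gamma)$. By part (3), its image in $K_1^\Gamma(E\Gamma)$ vanishes in $K_1^\Gamma(\underline E\Gamma)$. By (F1), that image is torsion. So $j\rho_1=\partial x$ for some $j\ge1$ and some $x\in K_0(\mathcal A)$.

By part (3) again, $\partial x=0$ in $S(\underline E\Gamma)$. So $x=\mu(x')$ for some $x'\in K_0^\Gamma(P')$, with $P'$ proper and cocompact. For every $h\ne1$, Proposition 5.2 now gives

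$$\eta_{\langle h\rangle}=\frac2j\operatorname{tr}_h\mu(x').$$

Only finitely many conjugacy classes have fixed points in $P'$, and all of them consist of torsion elements. The assertions follow from (F2). ∎

**Proof of Corollary B.** (1) Take the universal cover, and let $\alpha$ be a finite-dimensional unitary representation of $\Gamma$. Expand the heat kernel on $M$ as a sum over $\Gamma$. By Theorem A(1),

$$\eta(D_{M,\alpha})-\dim\alpha\cdot\eta_{(2)}(D)=\sum_{\langle h\rangle\ne\{1\}}\operatorname{Tr}\alpha(h)\,\eta_{\langle h\rangle}.$$

By Theorem A(4), the right side is a finite sum of algebraic numbers, and it vanishes if $\Gamma$ is torsion-free. Both kinds of rho invariant are integer combinations of such expressions.

(2) The connecting map sends the higher index to the higher rho invariant of the boundary [PS2, XY2]. The cover of each boundary component is induced from a connected regular cover whose deck group is a subgroup of $\Gamma$. Apply Theorem A(3) to each such cover and induce. The rho invariant of the boundary then vanishes over $\underline E\Gamma$. Exactness of the $C^*$-algebraic version of (3.1) finishes the proof. ∎

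## References

[BCH] P. Baum, A. Connes, N. Higson, *Classifying space for proper actions and K-theory of group C\*-algebras*, Contemp. Math. 167 (1994).

[BHS] P. Baum, N. Higson, T. Schick, *A geometric description of equivariant K-homology for proper actions*, in Quanta of Maths, AMS, 2010.

[Br] M. Braverman, *New proof of the cobordism invariance of the index*, Proc. Amer. Math. Soc. 130 (2002).

[CWXY] X. Chen, J. Wang, Z. Xie, G. Yu, *Delocalized eta invariants, cyclic cohomology and higher rho invariants*, arXiv:1901.02378.

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer.

[HSU] H. Hess, R. Schrader, D. Uhlenbrock, *Domination of semigroups and generalization of Kato's inequality*, Duke Math. J. 44 (1977).

[KL] H. Koch, T. Lamm, *Geometric flows with rough initial data*, Asian J. Math. 16 (2012).

[Lo] J. Lott, *Delocalized L²-invariants*, J. Funct. Anal. 169 (1999).

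[M1] Q. Ma, J. Wang, Z. Xie, G. Yu, B. Zhu, *Gromov's simplicial volume vanishing conjecture for positive scalar curvature*, arXiv:2606.29135.

[M2] Q. Ma, J. Wang, Z. Xie, G. Yu, B. Zhu, *Positive scalar curvature and higher Â-genera*, arXiv:2612.11678.

[O1] OpenAI, *An irrational-trace counterexample to reduced Baum–Connes*, preprint, 2026.

[O2] OpenAI, *Positive scalar curvature forces rational inessentiality*, preprint, 2026.

[O3] OpenAI, *The ℓ¹-Bass conjecture for discrete groups*, preprint, 2026.

[Pe] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.

[PS1] P. Piazza, T. Schick, *Bordism, rho-invariants and the Baum–Connes conjecture*, J. Noncommut. Geom. 1 (2007).

[PS2] P. Piazza, T. Schick, *Rho-classes, index theory and Stolz' positive scalar curvature sequence*, J. Topol. 7 (2014).

[WW] B.-L. Wang, H. Wang, *Localized index and L²-Lefschetz fixed point formula for orbifolds*, J. Differential Geom. 102 (2016).

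[WXY] J. Wang, Z. Xie, G. Yu, *ℓ¹-higher index, ℓ¹-higher rho invariant and cyclic cohomology*, arXiv:2206.09913.

[WY] R. Willett, G. Yu, *Higher Index Theory*, Cambridge University Press, 2020.

[XY] Z. Xie, G. Yu, *Delocalized eta invariants, algebraicity, and K-theory of group C\*-algebras*, arXiv:1805.07617.

[XY2] Z. Xie, G. Yu, *Positive scalar curvature, higher rho invariants and localization algebras*, Adv. Math. 262 (2014).

[Y1] G. Yu, *Localization algebras and the coarse Baum–Connes conjecture*, K-Theory 11 (1997).

[Y2] G. Yu, *Projections in reduced group C\*-algebras with prescribed trace values in (0,1)*, arXiv:2610.35674.
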